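\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P(\mathbb R^3)}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Prob}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\I}{\mathrm I}
\newcommand{\D}{\mathcal D}
\newcommand{\Q}{\mathcal Q}
\newcommand{\hF}{h_{\mathrm F}}
\newcommand{\hRW}{h_{\mathrm{RW}}}
\newcommand{\sA}{s_{\mathrm A}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{\textbf{On the dimension of stationary measures on $\PP$:\\ a short proof}}
\author{Claude}
\date{Autonomous unpublished manuscript}
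\maketitle

\begin{abstract}
Let $\nu$ be a finitely supported, Zariski dense probability measure on $\SL_3(\R)$, with stationary measure $\mu$ on $\PP$. Li, Pan and Xu proved that, under exponential separation, the Hausdorff dimension of $\mu$ is its Lyapunov dimension. We deduce this from the Ledrappier--Young formula in about two pages, with no separation hypothesis. The tools are Lusin's theorem, martingale convergence and one explicit test function. No inverse theorem, entropy growth theorem or Fourier decay is needed.

The same test function gives a short proof of their second theorem, which, under exponential separation, expresses the dimension of typical projections of $\mu$ through the random walk entropy.
\end{abstract}

\section{Introduction}

The group $\SL_3(\R)$ acts on the projective plane by maps that are not conformal and do not contract everywhere. Two questions about this action belong together.
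\begin{enumerate}
\item (\textbf{limit sets}) What is the Hausdorff dimension of the limit set of a discrete subgroup?
\item (\textbf{stationary measures}) What is the Hausdorff dimension of the stationary measure of a random walk?
\end{enumerate}
Li, Pan and Xu \cite{LPX} proved a formula that answers the second question under a separation hypothesis. They used it to answer the first for Anosov representations. We give a short proof of their formula, which also removes the hypothesis.

\subsection{Hausdorff dimension of limit sets}

For a convex cocompact Kleinian group, the dimension of the limit set is the critical exponent of the Poincar\'e series \cite{Sul}. The analogues of these groups in $\SL_3(\R)$ are as follows. Write $\sigma_1\ge\sigma_2\ge\sigma_3$ for singular values. A representation $\rho$ of a finitely generated hyperbolic group $\Gamma$ is \emph{Anosov} if $(\sigma_1/\sigma_2)(\rho\gamma)$ grows at least exponentially in the word length of $\gamma$. Its limit set $L(\rho)\subset\PP$ is the closure of the set of attracting fixed points. Its \emph{affinity exponent} $\sA(\rho)$ is the critical exponent of
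\[
\sum_{\gamma\in\Gamma}\varphi_s(\rho\gamma),\qquad
\varphi_s=(\sigma_2/\sigma_1)^{\min\{s,1\}}(\sigma_3/\sigma_1)^{\max\{s-1,0\}},\quad 0<s\le2 .
\]

\begin{thm}[{\cite[Theorem 1.2]{LPX}}]\label{thm:limit}
If $\rho$ is an irreducible Anosov representation into $\SL_3(\R)$, then $\dim L(\rho)=\sA(\rho)$. The function $\sA$ is continuous on the space of Anosov representations.
\end{thm}

The upper bound is due to Pozzetti, Sambarino and Wienhard \cite{PSW}. The lower bound is an application of the formula for stationary measures. So are the dimension jump in \cite{LPX} and the computation of the dimension of the Rauzy gasket in \cite{JLPX}.

\subsection{Dimension of stationary measures}

\subsubsection{The dimension formula}

Throughout, $\nu$ is a finitely supported probability measure on $\SL_3(\R)$ which is \emph{Zariski dense}, meaning that its support generates a Zariski dense subgroup. Its Lyapunov exponents satisfy $\lambda_1>\lambda_2>\lambda_3$, and we put $\chi_i=\lambda_1-\lambda_{i+1}$. There is a unique $\nu$-stationary measure $\mu$ on $\PP$. Its Furstenberg entropy and Lyapunov dimension are
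\[
\hF=\iint\log\frac{dg\mu}{d\mu}\,d(g\mu)\,d\nu(g),\qquad
\dim_{\mathrm{LY}}\mu=
\begin{cases}
\hF/\chi_1&\text{if }\hF\le\chi_1,\\
1+(\hF-\chi_1)/\chi_2&\text{if }\hF>\chi_1 .
\end{cases}
\]
Here is the main theorem.

\begin{thm}\label{thm:main}
For every finitely supported, Zariski dense probability measure $\nu$ on $\SL_3(\R)$,
\[
\dim\mu=\dim_{\mathrm{LY}}\mu .
\]
\end{thm}

For $\SL_2(\R)$ the corresponding formula goes back to Ledrappier \cite{Led}; see also \cite{HS}. Theorem \ref{thm:main} is \cite[Theorem 1.7]{LPX}, except that there $\nu$ is also required to be \emph{exponentially separated}. This means that, for some $C$ and all large $n$, distinct elements of $\supp\nu^{*n}$ are at distance more than $C^{-n}$ in a fixed left-invariant Riemannian metric.

\subsubsection{Projections of the stationary measure}

For $V\in\PP$, let $\Pi_V$ be the orthogonal projection of $\R^3$ onto $V^\perp$. Let $\pi_V\colon\PP\setminus\{V\}\to\mathbb P(V^\perp)$ be the induced map, the projection with centre $V$. Let $\nu^-$ be the image of $\nu$ under inversion, and $\mu^-$ its stationary measure. The random walk entropy is $\hRW=\lim_nH(\nu^{*n})/n$.

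\begin{thm}[{\cite[Theorem 1.8]{LPX}}]\label{thm:proj}
If $\nu$ is also exponentially separated, then for $\mu^-$-a.e.\ $V$,
\[
\dim\pi_V\mu=\min\{1,\hRW/\chi_1\}.
\]
\end{thm}

In \cite{LPX} this is proved first, and the dimension formula is a corollary. We go in the opposite order, because the dimension formula turns out to be much the easier of the two.

\subsubsection{The method and earlier work}

The Ledrappier--Young formula of Rapaport \cite{Rap} and Ledrappier--Lessa \cite{LL} reduces Theorem \ref{thm:main} to one implication: if the slices of $\mu$ along the lines through a typical $V$ have positive dimension, then $\dim\pi_V\mu=1$.

When the slices are not point masses, $\mu$ has two pieces that lie on opposite sides of a line and have the same projection $\eta$ from $V$. Lusin's theorem gives a set of centres $W$ near $V$ from which the two projections are still close \emph{in total variation}. But moving the centre by $r$ shifts the two projections by about $r$ in opposite directions. Martingale convergence provides such a centre at every small distance $r$ from $V$. So $\eta$ hardly notices a shift at any small scale, and this forces $\dim\eta=1$.

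The proof in \cite{LPX} builds on \cite{Hoc,HS,BHR}. It factors the projected maps through a five-dimensional group, linearizes the action of that group, derives porosity from Fourier decay, and applies Hochman's inverse theorem for entropy. We use no result of \cite{LPX}. Theorems \ref{thm:main} and \ref{thm:proj} rest only on the Ledrappier--Young formula and on classical facts, both of which \cite{LPX} needs as well.

The closest precedent for our proof of Theorem \ref{thm:main} is the work of Wu \cite{Wu}. The idea of comparing two nearby projections, with the slices as the source of a gain in dimension, is his. Li, Pan and Zhang \cite{LPZ} use it to prove the analogue of Theorem \ref{thm:main} for self-affine measures on $\R^d$, also without separation. They report an earlier use for non-linear planar systems by Li, Pan, Tong and Xu. In \cite{Wu,LPZ} the gain comes from an entropy increase theorem. The new point here is the comparison in total variation, which makes such a theorem unnecessary. Lusin's theorem and martingale convergence are combined in a similar spirit in the drift argument of Benoist and Quint \cite{BQ11}.

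Our proof of Theorem \ref{thm:proj} keeps the outline of \cite{Hoc}, with the test function in place of the inverse theorem. Lemma \ref{lem:porous} is a version of Hochman's uniform entropy dimension. Evaluating maps at finitely many points, and discarding bad centres by a union bound, are devices from \cite{HS,BHR,LPX}. The variance summation method of Kittle and Kogler also turns an entropy gap into fluctuations at single scales; see \cite{KK}, where a short proof of Hochman's theorem on the line is announced as well.

\subsection{Further questions}

For self-similar measures on the line, the formula with the random walk entropy is now known without separation \cite{OAI,KK}. Is the same true of Theorem \ref{thm:proj}? Does the argument of Section \ref{sec:main} extend to $\SL_d(\R)$?

\subsection*{Convention and notation}

Logarithms are in base $2$. We give $\PP$ the metric $d(\R v,\R w)=|v\wedge w|/(|v||w|)$. A projective point that appears inside a norm, a scalar product or a quadratic form stands for a unit vector spanning it. For a quadratic form $q$, the norm $\|q\|$ is the maximum of $|q|$ on the unit sphere. For a signed measure, $\|\cdot\|$ is the total variation norm.

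\medskip\noindent\textbf{Organization of the paper.}
After the preliminaries of Section \ref{sec:prelim}, Theorem \ref{thm:main} is proved in Section \ref{sec:main}. Sections \ref{sec:porosity}--\ref{sec:proj} serve only for Theorem \ref{thm:proj}. Section \ref{sec:limit} recalls how Theorem \ref{thm:limit} follows.

\section{Preliminaries}\label{sec:prelim}

\subsection{Regularity of stationary measures}

Let $g_1,g_2,\dots$ be independent with law $\nu$. Put $G_n=g_1\cdots g_n$ and $C_0=\max_{g\in\supp\nu}\|g\|\|g^{-1}\|$. The following facts are classical \cite{BL,BQ16}, and they apply equally to $\nu^-$. Theorem \ref{thm:main} needs only the first two.
\begin{itemize}
\item[(R1)] Almost surely $G_n\mu$ converges weakly to a point mass $\delta_\xi$. The point $\xi$ has law $\mu$, and $\xi=G_n\xi_n$, where $\xi_n$ is the limit point for the shifted sequence $g_{n+1},g_{n+2},\dots$.
\item[(R2)] The zero set of a non-zero quadratic form is $\mu$-null; in particular, so is every line. (The image of $\mu$ under $x\mapsto x\otimes x$ is stationary for the strongly irreducible action on $\mathrm{Sym}^2\R^3$, so it charges no hyperplane.)
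\item[(R3)] For non-zero $v\in\R^3$ and $w\in\wedge^2\R^3$, almost surely $\frac1n\log|G_n^{\top}v|\to\lambda_1$ and $\frac1n\log|G_n^{\top}w|\to\lambda_1+\lambda_2$.
\item[(R4)] There are $C,\theta>0$ such that $\mu\{x:|\langle x,w\rangle|\le r\}\le Cr^\theta$ for all unit vectors $w$ and all $r>0$ (Guivarc'h).
\item[(R5)] If $V$ has law $\mu^-$ and is independent of the $g_i$, then $(G_n^{-1}V,g_{n+1},g_{n+2},\dots)_{n\ge0}$ is a stationary ergodic sequence.
\end{itemize}

\begin{lem}\label{lem:kappa}
For every $\eps\in(0,1)$ there is $\kappa=\kappa(\eps)\in(0,\eps/6]$ such that, for all quadratic forms $q$ and all linear maps $T$ on $\R^3$,
\[
\mu\{x:|q(x)|<\kappa\|q\|\}\le\eps,\qquad \mu\{x:|Tx|<\kappa\|T\|\}\le\eps ,
\]
and the same holds for $\mu^-$.
\end{lem}

\begin{proof}
If the first bound fails for all $\kappa$, there are forms $q_i$ of norm one with $\mu\{|q_i|<1/i\}>\eps$. A limit point $q$ satisfies $\mu\{q=0\}\ge\eps$, contrary to (R2). For the second bound take $q(x)=|Tx|^2$.
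\end{proof}

\subsection{A Ledrappier--Young formula}

A measure $\eta$ is \emph{exact dimensional} of dimension $\alpha$ if $\log\eta(B(x,r))/\log r\to\alpha$ as $r\to0$, for $\eta$-a.e.\ $x$. Then $\dim\eta=\alpha$. Restrictions of $\eta$ to sets of positive measure have the same property, by the density theorem.

\begin{thm}[{\cite[Theorem 1.3]{Rap}; see also \cite{LL}}]\label{thm:LY}
There are $\gamma_1,\gamma_2\in[0,1]$ such that $\mu$ is exact dimensional,
\[
\dim\mu=\gamma_1+\gamma_2,\qquad \hF=\gamma_1\chi_1+\gamma_2\chi_2,
\]
and the following holds for $\mu^-$-a.e.\ $V$. The measure $\pi_V\mu$ is exact dimensional of dimension $\gamma_1$, and almost every conditional measure of $\mu$ on a fibre of $\pi_V$ is exact dimensional of dimension $\gamma_2$.
\end{thm}

\subsection{Dyadic partitions and the test function}\label{sec:test}

Let $X$ be a random point of $\R$ or $\R/\Z$. Assume that its law $\eta$ has compact support and is exact dimensional of dimension $\alpha<1$. Put $\beta=(1+\alpha)/2$.

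Let $u$ be uniform in $[0,1)$ and independent of all other random variables. Let $\D_j$ be the partition into the intervals $u+2^{-j}[i,i+1)$, and $\D_j(x)$ the interval containing $x$. The random shift ensures that
\begin{equation}\label{eq:cut}
\text{a given interval of length $t$ contains an endpoint of $\D_j$ with probability at most $2^jt$.}
\end{equation}
Entropies involving $\D_j$ are computed for fixed $u$ and then averaged. Changing $u$ alters $H(\D_j(X))$ by at most $1$, and $H(\D_j(X))=\alpha j+o(j)$ by \cite{You}.

Fix an integer $k\ge1$. For $j\ge k$ put
\[
\ell_j(x)=\log\frac{\eta(\D_{j-k}(x))}{\eta(\D_j(x))} .
\]
Call an interval of $\D_j$ \emph{heavy} if it has positive mass and $\ell_j\le\beta k$ on it. Call its points \emph{$j$-heavy}. Our test function is
\[
\psi_j(x)=\#\{\text{heavy intervals of $\D_j$ that lie in $\D_{j-k}(x)$, to the left of $\D_j(x)$}\}.
\]

\begin{lem}\label{lem:test}
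\begin{enumerate}
\item $0\le\psi_j\le2^{\beta k}$.
\item Let $x'\le x\le x''$ lie in one interval of $\D_{j-k}$. Then $\psi_j(x'')-\psi_j(x')\ge0$. This difference is at least $1$ if $x$ is $j$-heavy and $x''-x\ge2^{-j}$.
\item As $J\to\infty$,
\[
\frac1J\sum_{j=k}^J\E\,\ell_j(X)\to\alpha k,\qquad
\liminf\frac1J\sum_{j=k}^J\Prob(X\text{ is $j$-heavy})\ge1-\frac\alpha\beta .
\]
\end{enumerate}
\end{lem}

\begin{proof}
A heavy interval carries at least the fraction $2^{-\beta k}$ of the mass of the interval of $\D_{j-k}$ containing it. This gives (1). In (2), $\psi_j$ is non-decreasing on $\D_{j-k}(x)$. Under the extra hypotheses, $\D_j(x)$ is counted at $x''$ and not at $x'$. For (3), the terms $\E\,\ell_j(X)=H(\D_j(X))-H(\D_{j-k}(X))$ telescope, which gives the limit. The lower bound follows by Markov's inequality.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

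\begin{prop}\label{prop:dichotomy}
If $\gamma_2>0$, then $\gamma_1=1$.
\end{prop}

\subsection{Preparations: nearby centres of projection}

\begin{lem}\label{lem:lusin}
Every set of full $\mu^-$-measure contains a compact set $S$, with $\mu^-(S)>0$, on which $W\mapsto\|\pi_W(f\mu)\|$ is continuous for every $f\in L^1(\mu)$.
\end{lem}

\begin{proof}
The norm $\|\pi_W(f\mu)\|$ is the supremum of $\int\phi(\pi_Wx)f(x)\,d\mu(x)$ over continuous $\phi\colon\PP\to[-1,1]$. Since $\mu$ has no atoms, each integral is continuous in $W$ by dominated convergence. So the norm is a Borel function of $W$.

Lusin's theorem gives a set $S$ that works for all $f$ in a countable dense subset of $L^1(\mu)$. Replacing $f$ by $f'$ changes the norm by at most $\|f-f'\|_{L^1}$, for every $W$. Hence $S$ works for all $f$.
\end{proof}

\begin{lem}\label{lem:scales}
Let $S$ be a Borel set with $\mu^-(S)>0$. There are $V\in S$ and $C>1$ such that, for every small $r>0$, some $W\in S$ satisfies $r\le d(V,W)\le Cr$.
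\end{lem}

\begin{proof}
Let $F_n$ be the random walk with step law $\nu^-$, and let $V$ be its limit point, as in (R1). Then $F_n\mu^-(S)$ is the conditional probability that $V\in S$, given the first $n$ steps. It converges almost surely to $\mathbf 1_S(V)$. So we can fix a sample path with
\[
V\in S,\qquad F_n\mu^-\to\delta_V,\qquad F_n\mu^-(S)\to1 .
\]

Put $r_n=\|\Pi_VF_n\|/\|F_n\|$. Then $r_{n+1}\ge r_n/C_0>0$. We have $d(V,F_nx)=|\Pi_VF_nx|/|F_nx|$. Apply Lemma \ref{lem:kappa}, with $\eps=1/4$, to the numerator and to the denominator. It shows that
\begin{equation}\label{eq:annulus}
\kappa r_n\le d(V,F_nx)\le r_n/\kappa
\end{equation}
on a set of $x$ of $\mu^-$-measure at least $1/2$. Since $F_n\mu^-\to\delta_V$, it follows that $r_n\to0$. Since $F_n\mu^-(S)\to1$, for every large $n$ some point $W=F_nx$ of $S$ satisfies \eqref{eq:annulus}.

Given a small $r$, take the last $n$ with $\kappa r_n\ge r$. This $n$ is large, and $\kappa r_n<C_0r$. Therefore $r\le d(V,W)\le C_0\kappa^{-2}r$.
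\end{proof}

\subsection{Proof of Proposition \ref{prop:dichotomy}}

Suppose that $\gamma_2>0$ and $\alpha:=\gamma_1<1$. Take $S$ from Lemma \ref{lem:lusin}, inside the set of centres for which Theorem \ref{thm:LY} holds. Take $V\in S$ from Lemma \ref{lem:scales}.

\paragraph{Step 1: two measures with the same projection.}
Choose homogeneous coordinates with $V=[0:1:0]$, and identify $[x:y:1]$ with $(x,y)\in\R^2$. This chart has full $\mu$-measure, and the fibres of $\pi_V$ in it are the vertical lines. The $x$-marginal $\tau$ of $\mu$ is the image of $\pi_V\mu$ under a projective isomorphism. So it is exact dimensional of dimension $\alpha$. It has no atoms, by (R2).

Let $\mu_x$ be the conditional law of $y$ given $x$. As $\gamma_2>0$, almost no $\mu_x$ is a point mass. Hence there is a rational number such that $\mu_x$ charges both sides of it for a set of $x$ of positive measure. After a vertical translation, this number is $0$. Thus there are $M\ge1$ and $E\subset[-M,M]$, with $\tau(E)>0$, such that for $x\in E$ the measure $\mu_x$ charges both $[1/M,M]$ and $[-M,-1/M]$.

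Let $X$ have law $\eta=\tau|_E/\tau(E)$. Given $X$, draw $Y_+$ and $Y_-$ from $\mu_X$ conditioned on the first and on the second interval, respectively. The laws $m_\pm$ of $(X,Y_\pm)$ are absolutely continuous with respect to $\mu$, and $\pi_Vm_+=\pi_Vm_-$. By the choice of $S$,
\begin{equation}\label{eq:tv}
\|\pi_Wm_+-\pi_Wm_-\|\longrightarrow0\qquad\text{as $W\to V$ in $S$.}
\end{equation}

\paragraph{Step 2: moving the centre.}
Write $W=[a:1:b]$ and $r_W=|a|+|b|$. Near $V$, the quantity $r_W$ is comparable to $d(V,W)$. Projection from $W$ onto the $x$-axis is $\pi_W$ followed by a projective isomorphism. It sends $(X,Y_\pm)$ to
\[
X_\pm=\frac{X-aY_\pm}{1-bY_\pm}.
\]
So the laws of $X_+$ and $X_-$ differ in total variation by the quantity in \eqref{eq:tv}. Direct computation gives
\begin{equation}\label{eq:shift}
X_\pm-X=\frac{Y_\pm(bX-a)}{1-bY_\pm},\qquad bX_\pm-a=\frac{bX-a}{1-bY_\pm}.
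\end{equation}
The denominators lie in $[1/2,3/2]$ when $r_W\le1/(2M)$. Thus $bx-a$ has the same sign at the three points $X_-,X,X_+$. If this sign is positive, then $X_-<X<X_+$. If it is negative, then $X_+<X<X_-$.

Use the notation of Section \ref{sec:test} for $\eta$, and put $p=1-\alpha/\beta>0$. Since $\eta$ has compact support and no atoms, the compactness argument of Lemma \ref{lem:kappa} gives $c>0$ such that
\[
\Prob(|bX-a|<c\,r_W)\le p/4\qquad\text{for all }(a,b)\ne(0,0).
\]
For each large $j$, Lemma \ref{lem:scales} provides $W_j\in S$ with $(2M/c)2^{-j}\le r_{W_j}\le C2^{-j}$, where $C$ does not depend on $j$. Take $W=W_j$. By \eqref{eq:shift}, for a constant $C_1$ independent of $j$,
\begin{equation}\label{eq:size}
|X_+-X_-|\le C_12^{-j}\ \text{ always},\qquad
\Prob\bigl(\min\nolimits_\pm|X_\pm-X|<2^{-j}\bigr)\le p/4 .
\end{equation}

\paragraph{Step 3: detecting the shift.}
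Choose $k$ so large that $(1+2^{\beta k})C_12^{-k}\le p/4$. With $W=W_j$, put $\phi_j(x)=\sgn(bx-a)\,\psi_j(x)$. By Step 2 and Lemma \ref{lem:test}, the difference $\phi_j(X_+)-\phi_j(X_-)$ has the following properties.
\begin{itemize}
\item It is always at least $-2^{\beta k}$.
\item It is at least $0$ if $X_+$ and $X_-$ lie in one interval of $\D_{j-k}$. By \eqref{eq:cut} and \eqref{eq:size}, this condition fails with probability at most $C_12^{-k}$.
\item It is at least $1$ if, in addition, $X$ is $j$-heavy and both $|X_\pm-X|$ are at least $2^{-j}$.
\end{itemize}
Consequently
\[
\E[\phi_j(X_+)-\phi_j(X_-)]\ \ge\ \Prob(X\text{ is $j$-heavy})-\frac p4-\frac p4 .
\]
By Lemma \ref{lem:test}(3), the right side has upper limit at least $p/2$ as $j\to\infty$. But for each value of $u$, the function $\phi_j$ is bounded by $2^{\beta k}$, and $u$ is independent of $X_\pm$. So the left side tends to $0$ by \eqref{eq:tv}. This is a contradiction. \qed

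\begin{proof}[Proof of Theorem \ref{thm:main}]
Use Theorem \ref{thm:LY}. If $\gamma_2=0$, then $\hF=\gamma_1\chi_1\le\chi_1$ and $\dim\mu=\gamma_1=\hF/\chi_1$. If $\gamma_2>0$, then $\gamma_1=1$ by Proposition \ref{prop:dichotomy}. In that case $\hF=\chi_1+\gamma_2\chi_2>\chi_1$ and $\dim\mu=1+\gamma_2=1+(\hF-\chi_1)/\chi_2$.
\end{proof}

The two cases also show, with no separation hypothesis, that
\begin{equation}\label{eq:gamma1}
\gamma_1=\min\{1,\hF/\chi_1\}.
\end{equation}

\section{Entropy and porosity}\label{sec:porosity}

We now turn to Theorem \ref{thm:proj}. Write $\I(\cdot\,;\cdot)$ for mutual information. Given $G_n$, the point $\xi$ has law $G_n\mu$. So the definition of $\hF$ and the chain rule for Radon--Nikodym derivatives give
\begin{equation}\label{eq:hF}
\I(G_n;\xi)=n\hF .
\end{equation}
In particular $\hF\le\hRW$. Also $H(G_n)\ge n\hRW$, by subadditivity. In view of \eqref{eq:gamma1}, Theorem \ref{thm:proj} is reduced to the following statement.

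\begin{prop}\label{prop:entropies}
If $\nu$ is exponentially separated and $\gamma_1<1$, then $\hF=\hRW$.
\end{prop}

Until the end of Section \ref{sec:proj} we assume that $\alpha:=\gamma_1<1$, so that $\hF=\alpha\chi_1$. We take $V$ for which Theorem \ref{thm:LY} holds, and write $\Pi=\Pi_V$. We identify $\mathbb P(V^\perp)$ with $\R/\Z$ by the normalized angle. Then $2|x-y|\le d(x,y)\le4|x-y|$, where $|\cdot|$ is the distance on $\R/\Z$. The notation of Section \ref{sec:test} now refers to
\[
X=\pi_V\xi,\qquad\eta=\pi_V\mu .
\]

We shall use \emph{Fano's inequality} in this form. Suppose that, given $Z$, the variable $Y$ has at most $L$ possible values. Suppose also that, outside an event of probability $p$, it lies in a set of at most $L'$ values determined by $Z$. Then $H(Y\mid Z)\le1+\log L'+p\log L$.

\subsection{Contraction}

Let $s(G)\le1$ be the ratio of the two non-zero singular values of $\Pi G$. Call $x\in\PP$ \emph{$\kappa$-good for $G$} if $|\Pi Gx|\ge\kappa\|\Pi G\|$. By Lemma \ref{lem:kappa}, the $\kappa(\eps)$-good points have $\mu$-measure at least $1-\eps$.

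\begin{lem}\label{lem:contract}
\begin{enumerate}
\item $d(\pi_VGx,\pi_VGy)\ge s(G)\,d(\pi_{G^{-1}V}x,\pi_{G^{-1}V}y)$.
\item The map $\pi_VG$ sends all $\kappa$-good points into one arc of length at most $s(G)/\kappa$.
\item $s(G_{n+1})\ge s(G_n)/C_0$, and $\frac1n\log s(G_n)\to-\chi_1$ almost surely.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\Pi G=A\,\Pi_{G^{-1}V}$, where $A\colon(G^{-1}V)^\perp\to V^\perp$ is an isomorphism. Then $\|A\|=\|\Pi G\|$ and $s(G)=|\det A|/\|A\|^2$. Parts (1) and (2) follow from
\[
d(\R Av,\R Aw)=\frac{|\det A|\,|v\wedge w|}{|Av|\,|Aw|};
\]
for (2), let $w$ be a most expanded unit vector. Right multiplication by $g$ changes each singular value by a factor in $[\|g^{-1}\|^{-1},\|g\|]$, which gives the inequality in (3).

Finally, let $v_1,v_2$ be an orthonormal basis of $V^\perp$. Then $\|A\|$ is comparable to $\max_i|G^\top v_i|$, and $|\det A|=|G^\top(v_1\wedge v_2)|$. By (R3), the limit in (3) is $(\lambda_1+\lambda_2)-2\lambda_1=-\chi_1$.
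\end{proof}

\subsection{Most points are heavy at most scales}

\begin{lem}\label{lem:porous}
For $\mu^-$-a.e.\ $V$,
\[
\lim_{k\to\infty}\ \limsup_{J\to\infty}\ \frac1J\sum_{j=k}^J\Prob(X\text{ is not $j$-heavy})=0 .
\]
\end{lem}

\begin{proof}
Fix a rational $\eps\in(0,1)$, and put $\kappa=\kappa(\eps)$ and $V_n=G_n^{-1}V$. Let $B_n$ be the event that the ball of radius $4C_02^{-k}$ about $\pi_{V_n}\xi_n$ has $\pi_{V_n}\mu$-measure greater than $2^{-(\alpha-\eps)k}$. By (R5) and the ergodic theorem, for $\mu^-$-a.e.\ $V$ the events $B_n$ almost surely occur with a frequency $e_k$, which is the probability of $B_0$ when $V$ has law $\mu^-$. By exact dimensionality, $e_k\to0$ as $k\to\infty$.

For $j\ge k$ define the stopping time $n(j)=\min\{n\ge0:s(G_n)\le2^{k-j}\}$. By Lemma \ref{lem:contract}(3),
\[
2^{k-j}/C_0\le s(G_{n(j)})\le2^{k-j},\qquad n(j)/j\to1/\chi_1\ \text{ a.s.}
\]
In particular, $j\mapsto n(j)$ takes each value at most $1+\log C_0$ times. By Fatou's lemma, for large $k$,
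\begin{equation}\label{eq:bad}
\limsup_{J\to\infty}\frac1J\sum_{j=k}^J\Prob(B_{n(j)})\le\frac{(1+\log C_0)e_k}{\chi_1}\le\eps .
\end{equation}

Condition on $u$ and on $G=G_{n(j)}$. Then $X$ has law $\eta'=\pi_VG\mu$, and we note three facts.
\begin{itemize}
\item Outside $B_{n(j)}$ we have $\eta'(\D_j(X))\le2^{-(\alpha-\eps)k}$, by Lemma \ref{lem:contract}(1).
\item With probability at least $1-\eps$, the point $X$ lies in one of at most $2+1/\kappa$ fixed intervals of $\D_{j-k}$, by Lemma \ref{lem:contract}(2).
\item Each of these contains at most $2^{(\alpha-2\eps)k}$ intervals of $\D_j$ on which $\ell_j<(\alpha-2\eps)k$.
\end{itemize}
Hence, for large $k$,
\begin{equation}\label{eq:lowtail}
\Prob\bigl(\ell_j(X)<(\alpha-2\eps)k\bigr)\le\Prob(B_{n(j)})+\eps+(2+1/\kappa)2^{-\eps k}\le\Prob(B_{n(j)})+2\eps .
\end{equation}

So $\ell_j(X)$ is rarely much below its mean $\alpha k$, and therefore it is rarely much above. To be precise, since $\ell_j\ge0$,
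\[
\frac{\ell_j}k\ \ge\ \alpha-2\eps-\mathbf 1_{\{\ell_j<(\alpha-2\eps)k\}}+(\beta-\alpha)\mathbf 1_{\{\ell_j>\beta k\}} .
\]
Take expectations at $X$ and average over $j$. By Lemma \ref{lem:test}(3), \eqref{eq:bad} and \eqref{eq:lowtail}, the upper limit in the statement is at most $5\eps/(\beta-\alpha)$ for all large $k$.
\end{proof}

\subsection{Fine scales carry little information}

From now on $N=\lceil\chi_1n\rceil$.

\begin{lem}\label{lem:info}
Fix $k$ and a finite Borel partition $\Q$ of $\PP$, and put $Z=(G_n,\Q(\xi_n))$. Then, as $n\to\infty$,
\[
\sum_{j\ge N}\I\bigl(Z;\D_j(X)\mid\D_{j-k}(X)\bigr)=o(n).
\]
\end{lem}

\begin{proof}
The sequence $I_j=\I(Z;\D_j(X))$ is non-decreasing, and the $j$th term of the sum is $I_j-I_{j-k}$. So the sum is at most $k(\sup_jI_j-I_{N-k})$. By \eqref{eq:hF},
\[
\sup_jI_j\le\I(G_n;\xi)+\log\#\Q=\alpha\chi_1n+O(1).
\]

Let $\eps>0$ and let $n$ be large. By Lemma \ref{lem:contract}(2) and (3), with probability at least $1-2\eps$ the point $X=\pi_VG_n\xi_n$ lies in an arc of length $2^{\eps n-N}$ determined by $G_n$. Since $\eps$ is arbitrary, Fano's inequality gives $H(\D_{N-k}(X)\mid G_n)=o(n)$. Thus
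\[
I_{N-k}\ge H(\D_{N-k}(X))-o(n)=\alpha\chi_1n-o(n). \qedhere
\]
\end{proof}

\section{Exponential separation}\label{sec:separation}

Let $v$ be a unit vector in $V$. For $G,G'\in\SL_3(\R)$ consider the quadratic form $q_{G,G'}(x)=\langle v,Gx\times G'x\rangle$. Its absolute value is $|\Pi Gx\wedge\Pi G'x|$, so
\begin{equation}\label{eq:dist}
d(\pi_VGx,\pi_VG'x)=\frac{|q_{G,G'}(x)|}{|\Pi Gx|\,|\Pi G'x|}.
\end{equation}
We measure the distance between the maps $\pi_VG$ and $\pi_VG'$ by
\[
\Delta(G,G')=\frac{\|q_{G,G'}\|}{\|\Pi G\|\,\|\Pi G'\|}.
\]

\begin{lem}\label{lem:sep}
Let $\nu$ be exponentially separated. There is $C$ such that, for $\mu^-$-a.e.\ $V$ and all large $n$, distinct $G,G'\in\supp\nu^{*n}$ satisfy $\Delta(G,G')\ge2^{-Cn}$.
\end{lem}

\begin{proof}
Put $B=G^{-1}G'$. By left invariance of the metric, $\|B-\mathrm{Id}\|\ge2^{-O(n)}$.

We claim that $B$ is also at distance at least $2^{-O(n)}$ from all scalar matrices. Suppose that $\|B-t\,\mathrm{Id}\|=e<1/2$. The singular values of $B$ are within $e$ of $|t|$ and have product $1$, so $\bigl||t|-1\bigr|\le e$. The segment from $t\,\mathrm{Id}$ to $B$ consists of invertible matrices, so $t^3>0$. Hence $\|B-\mathrm{Id}\|\le2e$, which proves the claim.

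The quadratic map $x\mapsto x\times Bx$ depends linearly on $B$, and it vanishes identically only for scalar $B$. So there is a unit vector $x$, not depending on $V$, such that
\[
w=Gx\times G'x=(G^{\top})^{-1}(x\times Bx)
\]
has norm at least $2^{-O(n)}$. Now $\|q_{G,G'}\|\ge|\langle v,w\rangle|$. By (R4) for $\mu^-$, we have $|\langle v,w\rangle|\ge2^{-Dn}|w|$ outside a set of $V$ of measure $O(2^{-\theta Dn})$. There are at most $(\#\supp\nu)^{2n}$ pairs $(G,G')$. For large $D$, the Borel--Cantelli lemma therefore applies. Since $\|\Pi G\|\|\Pi G'\|\le2^{O(n)}$, the lemma follows.
\end{proof}

\section{Proof of Theorem \ref{thm:proj}}\label{sec:proj}

It remains to prove Proposition \ref{prop:entropies}. Suppose that $c:=(\hRW-\hF)/2$ is positive. Fix $V$ for which Lemmas \ref{lem:porous} and \ref{lem:sep} hold.

Fix six points of $\PP$ that lie on no conic. There is $c_1>0$ such that every rotated copy $x_1,\dots,x_6$ of them satisfies
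\begin{equation}\label{eq:six}
\max_i|q(x_i)|\ge c_1\|q\|\qquad\text{for all quadratic forms }q .
\end{equation}
Fix an integer $C>\chi_1$ that exceeds the constant of Lemma \ref{lem:sep}. Then choose
\[
m=\lceil22C/c\rceil,\qquad
0<\eps<\min\Bigl\{1,\frac c{6+18\chi_1},\frac c{260C}\Bigr\},\qquad
\kappa=\kappa(\eps).
\]
Steps 3 and 4 will fix $\Q$, $a$ and $k$, none of which depends on $n$. Throughout, $n$ is large and $G=G_n$.

\paragraph{Step 1: an entropy gap.}
Call a matrix \emph{regular} if all of $x_1,\dots,x_6$ are $\kappa$-good for it. A coordinate of a uniform point on the sphere is uniform on $[-1,1]$. So, for a uniformly random rotation, any given matrix fails to be regular with probability at most $6\kappa\le\eps$. By Fubini's theorem we can fix a rotation, depending on $n$, such that $\Prob(G\text{ is not regular})\le\eps$ and such that
\[
\Phi(G)=(\pi_VGx_1,\dots,\pi_VGx_6)\in(\R/\Z)^6
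\]
is defined on $\supp\nu^{*n}$. Give the torus the supremum metric. By \eqref{eq:dist} and \eqref{eq:six},
\begin{equation}\label{eq:Phi}
\frac{c_1}4\Delta(G,G')\le|\Phi(G)-\Phi(G')|\le\frac{\Delta(G,G')}{\kappa^2}.
\end{equation}
The first inequality always holds, and the second holds when $G$ and $G'$ are regular.

Let $\Phi_j$ be the standard dyadic cube of side $2^{-j}$ that contains $\Phi(G)$, and put $H_j=H(\Phi_j)$. By Lemma \ref{lem:sep} and \eqref{eq:Phi}, the cube $\Phi_{Cn}$ determines $G$. Hence $H_{Cn}\ge n\hRW$.

With probability at least $1-3\eps$, the matrix $G$ is regular, $\xi_n$ is $\kappa$-good for it, and $s(G)/\kappa\le2^{\eps n-N}$. In that event, Lemma \ref{lem:contract}(2) puts all six coordinates of $\Phi(G)$ within $2^{\eps n-N}$ of $X$. By Fano's inequality,
\[
H_N\le H(\D_N(X))+6\eps n+18\eps N+O(1)\le n\hF+(6+18\chi_1)\eps n+o(n).
\]
By the choice of $\eps$,
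\begin{equation}\label{eq:gap}
H_{Cn}-H_N\ge cn .
\end{equation}

\paragraph{Step 2: pairs at many scales.}
For $N\le j<Cn$, let $G'_j$ be a conditionally independent copy of $G$ given $\Phi_j$. We take the pair $(G,G'_j)$ independent of $\xi_n$ and $u$. This pair is exchangeable, and $|\Phi(G)-\Phi(G'_j)|\le2^{-j}$. Put
\[
p_j=\Prob\bigl(|\Phi(G)-\Phi(G'_j)|\ge2^{-j-m}\bigr).
\]
By conditional independence and Fano's inequality,
\[
H_{j+m}-H_j=H(\Phi_{j+m}\mid G'_j)\le1+\log3^6+6mp_j\le11+6mp_j .
\]
Sum over $N\le j<Cn$. The left sides add up to at least $m(H_{Cn}-H_{N+m})$, which is at least $m(cn-6m)$ by \eqref{eq:gap}. Since $11C\le mc/2$, we obtain
\begin{equation}\label{eq:pairs}
\sum_{N\le j<Cn}p_j\ge\frac{cn}{13}.
\end{equation}

\paragraph{Step 3: the direction of the shift.}
Let $\Q$ be a finite Borel partition of $\PP$ into sets of diameter less than $\kappa/8$. Write $G'=G'_j$ and $q=q_{G,G'}$. With probability at least $p_j-5\eps$, all of the following hold:
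\begin{itemize}
\item $G$ and $G'$ are regular, and $|\Phi(G)-\Phi(G')|\ge2^{-j-m}$;
\item $\xi_n$ is $\kappa$-good for both $G$ and $G'$, and $|q(\xi_n)|\ge\kappa\|q\|$.
\end{itemize}
Consider this event. By \eqref{eq:Phi}, $\kappa^22^{-j-m}\le\Delta(G,G')\le(4/c_1)2^{-j}$. The three inequalities in the second item hold, with $\kappa/2$ in place of $\kappa$, on the whole ball of radius $\kappa/8$ about $\xi_n$. By \eqref{eq:dist}, every $x$ in this ball satisfies
\[
2^{-j-a}\le|\pi_VG'x-\pi_VGx|\le2^{-j+a},
\]
where $a$ is a positive integer depending only on $\kappa$, $m$ and $c_1$. Represent the difference $\pi_VG'x-\pi_VGx$ by a number in $(-1/2,1/2)$. It is continuous and non-zero on the ball, so its sign is constant there. The ball contains $\Q(\xi_n)$.

Define $t_j=\pm1$ if
\[
\pm(\pi_VG'x-\pi_VGx)\in[2^{-j-a},2^{-j+a}]\qquad\text{for all }x\in\Q(\xi_n),
\]
and $t_j=0$ otherwise. Then $t_j$ is a function of $(G,G',\Q(\xi_n))$, it changes sign when $G$ and $G'$ are exchanged, and
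\begin{equation}\label{eq:t}
\Prob(t_j\ne0)\ge p_j-5\eps .
\end{equation}

\paragraph{Step 4: detecting the shift.}
Choose $k$ so large that $(1+2^{\beta k+1})2^{2a-k}\le\eps$ and that the upper limit in Lemma \ref{lem:porous} is at most $\eps$. Let $\phi_j$ be $\psi_{j+a}$ minus its $\eta$-average on each interval of $\D_{j+a-k}$ of positive mass. Then $|\phi_j|\le2^{\beta k}$. The points $X=\pi_VG\xi_n$ and $X'=\pi_VG'\xi_n$ both have law $\eta$. We estimate
\[
T_j=\E\bigl[t_j(\phi_j(X')-\phi_j(X))\bigr]
\]
from both sides.

\emph{Lower bound.} By \eqref{eq:cut}, the probability that $t_j\ne0$ and the short arc between $X$ and $X'$ contains an endpoint of $\D_{j+a-k}$ is at most $2^{2a-k}$. On that event the integrand is at least $-2^{\beta k+1}$. Off that event, Lemma \ref{lem:test}(2) shows that the integrand is non-negative, and is at least $1$ when $t_j\neq0$ and both points are $(j+a)$-heavy. With \eqref{eq:t}, this gives
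\[
T_j\ge p_j-6\eps-2\,\Prob\bigl(X\text{ is not $(j+a)$-heavy}\bigr).
\]
The last probabilities sum to at most $2\eps Cn$. By \eqref{eq:pairs},
\begin{equation}\label{eq:lower}
\sum_{N\le j<Cn}T_j\ge\frac{cn}{13}-10\eps Cn\ge\frac{cn}{26}.
\end{equation}

\emph{Upper bound.} By exchangeability, $T_j=-2\,\E[t_j\phi_j(X)]$. Put $Z=(G,\Q(\xi_n))$. Given $G$, the matrix $G'$ is independent of $(\xi_n,u)$. So we may replace $t_j$ here by $\E[t_j\mid Z]$, which has modulus at most $1$.

For fixed $u$, the variable $\phi_j(X)$ is a function of $\D_{j+a}(X)$, and it has mean zero given $\D_{j+a-k}(X)$. Pinsker's inequality says that two laws differ in total variation by at most twice the square root of their relative entropy. Apply it to the laws of $\D_{j+a}(X)$ given $(Z,\D_{j+a-k}(X))$ and given $\D_{j+a-k}(X)$ alone. With Jensen's inequality, it yields
\[
|T_j|\le2\,\E\Bigl|\E\bigl[\phi_j(X)\mid Z,\D_{j+a-k}(X),u\bigr]\Bigr|
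\le2^{\beta k+2}\sqrt{\I\bigl(Z;\D_{j+a}(X)\mid\D_{j+a-k}(X)\bigr)} .
\]
By the Cauchy--Schwarz inequality and Lemma \ref{lem:info},
\[
\sum_{N\le j<Cn}|T_j|\le2^{\beta k+2}\sqrt{Cn\cdot o(n)}=o(n).
\]
This contradicts \eqref{eq:lower}. Proposition \ref{prop:entropies} follows, and with it Theorem \ref{thm:proj}. \qed

\section{Proof of Theorem \ref{thm:limit}}\label{sec:limit}

This deduction is the one in \cite[Section 8]{LPX}. We include it for completeness.

By \cite[Theorem B]{PSW}, $\dim L(\rho)\le\sA(\rho)$. Suppose first that $\rho(\Gamma)$ is Zariski dense. The variational principle of \cite{JLPX} states that, for every $\eps>0$, some finitely supported, Zariski dense $\nu$ on $\rho(\Gamma)$ has $\dim_{\mathrm{LY}}\mu\ge\sA(\rho)-\eps$. The set $L(\rho)$ is compact and invariant, so it carries the unique stationary measure $\mu$. Theorem \ref{thm:main} then gives $\dim L(\rho)\ge\sA(\rho)-\eps$.

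Otherwise, the Zariski closure of $\rho(\Gamma)$ is an irreducible, proper, semisimple subgroup without compact factors \cite[Corollary 2.20]{BCLS}. It is therefore conjugate to $\mathrm{SO}(2,1)$. Then $\rho(\Gamma)$ is a convex cocompact group of isometries of the hyperbolic plane, with critical exponent $\sA(\rho)$ and limit set $L(\rho)$ on a conic. So \cite{Sul} applies.

For continuity, let $t(\rho,s)$ be the critical exponent of $t\mapsto\sum_\gamma\varphi_s(\rho\gamma)^t$. For fixed $s$, it is continuous in $\rho$; see \cite[Corollary 4.4]{Sam}, \cite{BCLS} and \cite[Corollary 4.9]{PS}. Since $\varphi_s^{1/s}$ is non-increasing in $s$, we have $t(\rho,s)>1$ for $s<\sA(\rho)$, and $t(\rho,s)<1$ for $s>\sA(\rho)$. Both inequalities persist when $\rho$ is perturbed, so $\sA$ is continuous. \qed

\end{document}
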